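\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Tilings of the Sphere by Arbitrarily Small Congruent Tiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We tile the sphere by finitely many congruent compact sets of arbitrarily small diameter. The tile is the closure of its interior, and its boundary has area zero. Adding arcs makes the tile connected, which gives a positive answer to part (c) of Ruziewicz's Problem 60 in the Scottish Book for closed connected sets. The interior of the tile is not connected.
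\end{abstract}

\tableofcontents

\section{Introduction}

The classification of tilings of the sphere by congruent tiles goes back to Sommerville \cite{so}. For edge-to-edge tilings, it was finished for triangles by Ueno and Agaoka \cite{ua}, and for all polygons by Cheung, Luk and Yan \cite{cly1,cly2}. There are further results on tilings that are not edge-to-edge \cite{dawson} and on curved tiles \cite{jlwwy}. These tilings can have any large number of tiles, but the tiles never become small. In the earth map families they only become thin. The smallest tile we know in the literature is the triangle of the barycentric subdivision of the dodecahedron, whose diameter is about $37^\circ$.

Whether this is unavoidable is Problem 60 of the Scottish Book \cite{scottish}, also recorded in \cite[Problem C8]{cfg}. Ruziewicz asked whether, for every $\eps>0$, the sphere is a finite union of closed, connected, congruent regions of diameter less than $\eps$, with no common interior points. He proposed three versions, in which the boundaries are (a) polygons, (b) curves of finite length, (c) sets of measure zero.

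Our main result shows that small tiles exist.

\begin{theorem*}
For every $\eps>0$, there are a compact set $T\subset S^2$ and rotations $\gamma_1,\dots,\gamma_f$ with the following properties.
\begin{enumerate}
\item $T$ has diameter less than $\eps$.
\item $T$ is the closure of its interior, and $\partial T$ has area zero.
\item $\gamma_1T,\dots,\gamma_fT$ cover the sphere and have disjoint interiors.
\end{enumerate}
\end{theorem*}

\begin{corollary*}
For every $\eps>0$, the sphere is a finite union of closed, connected, congruent sets of diameter less than $\eps$, with disjoint interiors and with boundaries of measure zero.
\end{corollary*}

The corollary answers version (c), when a region is understood to be a closed connected set. Its tile is $T$ together with some arcs. We do not obtain a connected interior, and we do not settle (a), (b), or the question for topological discs. The number of tiles is very large, and we do not estimate it.

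To our knowledge, the theorem was not known even for measurable tiles. The closest earlier work concerns dividing the sphere into congruent pieces. Generic rotations allow pieces with the property of Baire, by work of Conley, Marks and Unger \cite{cmu} in the line of Dougherty and Foreman \cite{df}. However, Conley, Greb\'\i k and Pikhurko \cite{cgp} proved that generic rotations never allow measurable pieces. Therefore the rotations in the theorem must be special.

Our rotations come from two finite cyclic groups. One acts about the poles. As in an earth map tiling, it reduces the problem to a single thin timezone. The other acts about the center of the tile. It lets us move a part of the tile in a way that most copies do not notice. Such moves push any error toward the equator, where the errors are cancelled by an infinite process.

The overall scheme is the absorbing method for hypergraph matchings \cite{rrs}, with a final covering step as in \cite{gklo}. Pushing errors by an extreme point is the idea behind support theorems for Radon transforms \cite{helgason}. The infinite process gains accuracy by reordering words, as in the Solovay--Kitaev algorithm \cite{dn,bg}. As in the Jordan measurable circle squaring of M\'ath\'e, Noel and Pikhurko \cite{mnp}, it settles larger and larger polygons for good.

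Section \ref{construction} describes the rotations, and Section \ref{technique} collects the tools. Section \ref{square} contains the infinite process, and does not depend on the other sections. In Section \ref{absorber}, we build the parts of the tile that absorb errors. In Section \ref{most}, we tile most of the remaining sphere. In Section \ref{whole}, we finish the tiling.

\section{Construction}\label{construction}

A {\em polygon} is a finite union of geodesic triangles. We ignore sets of area zero, and call a set {\em almost open} if it differs from an open set by such a set. The {\em height} of a point is its third coordinate. A function is {\em zonal} if it depends only on the height. The letter $C$ denotes constants that may change from line to line.

\subsection{Rings}

Fix a small $\eps>0$ and a point $c$. Let $B$ be the open disc of center $c$ and radius $4\eps$. Let $\Lambda$ be the group of $N$ rotations about the polar axis. We will fix rotations $g_1,\dots,g_k$, called {\em positions}, and then take $N$ large. The orbits $\Lambda g_ix$ are the $k$ {\em images} of $x\in B$. For $A\subset B$, let
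\[
[A]=\sum_{\lambda\in\Lambda}\sum_{i=1}^k\one_{\lambda g_iA}.
\]

\begin{lemma}\label{reduce}
The theorem and the corollary follow if, for every small $\eps$, there is an almost open $A\subset B$ with $[A]=1$.
\end{lemma}

\begin{proof}
We may assume $A$ is open. Then its copies $\lambda g_iA$ are disjoint. The boundary of one copy misses all the copies, and so has area zero. The closures of the copies cover the sphere and have disjoint interiors. Therefore $T=\bar A$ works, with diameter at most $8\eps$.

For the corollary, take a small square containing $T$ in a gnomonic chart. For each proper dyadic subsquare meeting $\partial T$, join its center to the center of its parent. These segments together with $\partial T$ form a compact connected set of area zero, which meets every component of $T$. Adding it to $T$ does not change the interior.
\end{proof}

\subsection{Switches}

Let $q$ be an odd multiple of $3$ with $q\ge m+2$, where $m$ is the absolute constant of Section \ref{square}. Choose rotations $h_0,\dots,h_l$, such that $h_0c$ is within $\eps/10$ of the equator, and every interval of latitudes of length $\eps/2$ contains the latitude of one of $h_1c,\dots,h_lc$. Choose distinct primes $p_1,\dots,p_l$ not dividing $2q$.

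Let $G$ be the group of $M=qp_1\cdots p_l$ rotations about $c$. For $1\le j\le l$, let $G_j\subset G$ have index $p_j$, and let $s_j\in G$ have order $p_j$. Let $G_0=\{1\}$, and let $s=s_0\in G$ have order $3$. In Section \ref{bulk}, we add more rotations $h_j$, $j>l$, called the {\em bulk}, for which $G_j=G$.

The positions are the elements of all the sets $h_jG_j$. They have two {\em switching properties}.
\begin{itemize}
\item Replacing $x$ by $s_jx$, $1\le j\le l$, only changes the images under $h_jG_j$ and $h_0$.
\item Replacing $x$ by $tx$, where $t\in G$ and $t^q=1$, only changes the image under $h_0$.
\end{itemize}

The {\em axis} of a rotation $g$ will mean the point $a$ that $g$ sends to the north pole. Then $gx$ has height $\langle x,a\rangle$. By {\em the axes} we mean those of all the elements of all $h_jG$. By {\em the heights of $x$} we mean the numbers $\langle x,a\rangle$ for all these axes. We choose the $h_j$ generically, so that
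\begin{equation}\label{generic}
\text{any three axes are linearly independent.}
\end{equation}
The {\em belt} is the set of points within $\eps$ of the equator, and $\Omega$ is its interval of heights.

\begin{lemma}\label{sweep}
\begin{enumerate}
\item The map $x\mapsto(\text{height of }h_0x,\text{ height of }h_0sx)$ has an analytic inverse $X$ near $\Omega\times\Omega$, with values within $3\eps$ of $c$.
\item If $\eps\le|\theta|\le\pi/2$, then there are $j\in\{1,\dots,l\}$ and $x$ within $3\eps/4$ of $c$, such that $h_jx$ has latitude $\theta$, and all other points of $h_jGx\cup h_0Gx$ are strictly closer to the equator.
\end{enumerate}
\end{lemma}

\begin{proof}
The gradients of the two heights at $c$ have length close to $1$ and make the angle $2\pi/3$. Therefore the map is close to an invertible linear map on $B$, and the preimage of $\Omega\times\Omega$ lies within about $2.2\eps$ of $c$.

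For the second part, assume $\theta>0$. Choose $h_jc$ with latitude $\theta-\rho$, where $\eps/4\le\rho\le3\eps/4$. Let $h_jx$ be the top of the circle of center $h_jc$ and radius $\rho$. The rest of the circle has latitudes in $[\theta-3\eps/2,\theta)$, and $h_0Gx$ lies in the interior of the belt.
\end{proof}

Fix a smooth function $0\le\varphi\le1$ of the distance to $c$, with compact support in $B$, and equal to $1$ within $3\eps$ of $c$. For a function $f$ on the sphere, let
\[
H_f(x)=\sum_{i=1}^kf(g_ix).
\]

\begin{lemma}\label{zonal}
There is $C_0$, independent of the bulk, such that for every integrable zonal $f$ there is a constant $f_0$ with $\|f-f_0\|_1\le C_0\int\varphi|H_f|$.
\end{lemma}

\begin{proof}
Let $\mu=\int\varphi|H_f|$. We have $H_f(x)-H_f(sx)=f(h_0x)-f(h_0sx)$. By the first part of Lemma \ref{sweep}, this gives
\[
\iint_{\Omega\times\Omega}|f(z)-f(z')|\,dz\,dz'\le C\mu.
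\]
Let $f_0$ be the mean of $f$ on the belt, and let $\Theta(t)$ be the integral of $|f-f_0|$ over the latitudes $|\theta|\le t$. Then $\Theta(\eps)\le C\mu$.

For $1\le j\le l$, the difference $H_f(x)-H_f(s_jx)$ is $(f-f_0)(h_jx)$ plus a signed sum of values of $f-f_0$ at other points of $h_jGx\cup h_0Gx$. By the second part of Lemma \ref{sweep} and compactness, there are $\gamma>0$ and finitely many open sets $O$, each with an index $j$, with two properties. The sets $h_jO$ meet all latitudes outside the belt. For $x\in O$, the other points are closer to the equator than $h_jx$ by at least $\gamma$. Integrating over these sets gives $\Theta(t+\gamma)\le C(\mu+\Theta(t))$ for $t\ge\eps$. Finitely many repetitions finish the proof. The bulk cancels in all the differences.
\end{proof}

\subsection{The Bulk}\label{bulk}

Let $\Phi$ be the zonal function obtained by averaging $\sum_i\varphi\circ g_i^{-1}$ over circles of latitude. Let $\Phi_0$ be its mean on the sphere.

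\begin{lemma}\label{quadrature}
The bulk can be chosen so that $|\Phi-\Phi_0|<\min\{\frac1{2C_0},\frac{\Phi_0}2\}$, and every interval of latitudes of length $\eps$ contains the latitudes of two bulk points $h_jc$.
\end{lemma}

\begin{proof}
Write $\varphi(x)=\chi(\langle x,c\rangle)$ with $\chi$ smooth. If $gc$ has height $z$, then $g$ contributes to $\Phi$, at height $y$, the mean over $t$ of
\[
\chi\bigl(zy+\sqrt{(1-z^2)(1-y^2)}\cos t\bigr).
\]
This mean $\mathcal K(z,y)$ is even in the square root, and so is smooth on $[-1,1]^2$. By symmetry, its mean over $z$ does not depend on $y$.

Take a large $k\equiv\sum_{j\le l}|G_j|$ mod $M$. Let $\Psi(z)$ be the number of positions $g$ with $gc$ of height at most $z$, minus $k(z+1)/2$. Let $z$ increase from $-1$, and add a bulk rotation whenever $\Psi$ drops to $-M/2$. Then $\Psi$ is bounded independently of $k$. Outside a bounded number of intervals of length $O(1/k)$, it is a sawtooth of mean zero and period $2M/k$. Moreover, $\Psi(1)$ is a multiple of $M$ in $[-M/2,M/2]$. Therefore $\Psi(1)=0$, and there are $k$ positions. Integrating by parts twice gives
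\[
\Phi-\Phi_0=-\int\Psi\,\partial_z\mathcal K\,dz=O(1/k).\qedhere
\]
\end{proof}

The conditions in the lemma survive a small generic perturbation of the bulk. We fix such a perturbation, satisfying \eqref{generic} and the conditions in the next proof. From now on, constants may depend on the positions.

\subsection{Polar Caps}

\begin{lemma}\label{caps}
There is $\sigma_0>0$ such that, for all small $\sigma>0$, there is a finite union $I_\sigma$ of closed intervals, of total length $O(\sigma)$, with the following properties.
\begin{enumerate}
\item For large $N$, there is a union $A_0\subset B$ of two triangles with $[A_0]\le1$. The support of $[A_0]$ consists of two regular $N$-gons of circumradius $\sigma$ about the poles, and a set with heights in $I_\sigma$. The latter fills a fraction $O(\sigma)$ of each circle of latitude.
\item Every $z\in(-1,1)$ is the height of an image of some $x\in B$, whose other $k-1$ images have heights outside $I_\sigma$ and are farther than $\sigma_0$ from the poles.
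\end{enumerate}
\end{lemma}

\begin{proof}
Take four bulk rotations, two sending $c$ within $\eps$ of each pole. Let $o_1,o_2$ and $o_3,o_4$ be the points they send to the north and south poles respectively. Let $\Gamma_i$ be the geodesic ray leaving $o_i$ in the direction of the counterclockwise rotation about $c$.

Consider $\langle x,a\rangle$ along $\Gamma_i$, where $a\ne\pm o_i$ is the axis of a position. Its derivative at $o_i$ is a positive multiple of $\det(c,o_i,a)$. Since $M$ is odd, these derivatives are nonzero for a generic bulk. The initial values are then distinct, except for the identities
\[
\langle o_i,\pm to_j\rangle=\langle o_j,\pm t^{-1}o_i\rangle,\quad t\in G,
\]
where $o_i,o_j$ belong to the same pole and may be equal. In these cases the derivatives have opposite signs, because $\det(c,o_i,to_j)=-\det(c,o_j,t^{-1}o_i)$. Therefore, on short initial segments without the points $o_i$, the $4(k-1)$ heights run through disjoint intervals that stay away from $\pm1$.

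Let $I_\sigma$ consist of the closed intervals traced by the initial segments of length $2\sigma$ of $\Gamma_1,\Gamma_3$. For $i=1,3$, take the isosceles triangle with apex $o_i$, apex angle $2\pi/N$, and legs of length $\sigma$, one of which lies on $\Gamma_i$. One image of the triangle fills an $N$-gon. For large $N$, each other image has heights in its own interval of $I_\sigma$. Its representative meets each circle of latitude in an arc of length $O(\sigma/N)$. This proves the first part.

For $z$ near $\pm1$, the second part holds with $x$ on $\Gamma_2$ or $\Gamma_4$. Any other $z$ is attained along an arc in $B$. By \eqref{generic}, we may pick $x$ on the arc whose other heights avoid $\pm1$ and the finite set $\bigcap_\sigma I_\sigma$. Compactness gives a uniform margin.
\end{proof}

\section{Technique}\label{technique}

\subsection{Counting}

A {\em level circle} of an axis $a$ is a circle $\langle x,a\rangle=z$. If $g$ has axis $a$, then the points $x$ with $gx$ in a given $\Lambda$-orbit are $N$ equally spaced points on a level circle.

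\begin{lemma}\label{count}
Take a level circle of $a$, of Euclidean radius $\rho$. Let $u(x)$ be $\langle x,a'\rangle$ for an axis $a'\ne a$, or $\langle x,a'-a''\rangle$ for distinct axes $a',a''$. For measurable $0\le\zeta\le1$ on the line, the mean of $\zeta(u(x))$ over the circle is at most $C\sqrt{\|\zeta\|_1/\rho}$. If $\zeta$ is the indicator of a union of intervals of length at least $1/N$, the same holds for the mean over $N$ equally spaced points.
\end{lemma}

\begin{proof}
By \eqref{generic}, $u$ is a sinusoid of amplitude at least $\rho/C$ on the circle. Its distribution has the arcsine density, and the mean is largest when $\zeta$ is the indicator of the two ends of the range. This gives the first bound. For the second, enlarge each interval by $4\pi/N$ on both sides.
\end{proof}

\subsection{Independence}

A uniformly bounded sequence of $\Lambda$-invariant functions $F_N$ is {\em regular} if $\|F_N\circ\gamma-F_N\|_1\le CN\alpha$ for every rotation $\gamma$ of angle $\alpha$. Examples are $O(N)$-Lipschitz functions, and indicators of sets of perimeter $O(N)$. Products and Lipschitz functions of regular sequences are regular. We pass to subsequences freely, so that weak limits exist as $N\to\infty$. These limits are zonal.

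\begin{lemma}\label{independent}
Let $F_N,F_N'$ be regular, with weak limits $f,f'$. If $g,g'$ have nonparallel axes, then $F_N(gx)F_N'(g'x)$ converges weakly to $f(gx)f'(g'x)$.
\end{lemma}

\begin{proof}
Let $a,a'$ be the axes, at distance $d$. On either side of the great circle through them, use the distances $\theta,\theta'$ from $x$ to $a,a'$ as coordinates. Let $\alpha,\alpha'$ be the angles of the triangle $aa'x$ at $a,a'$. Up to signs and constants, these are the longitudes of $gx,g'x$.

By regularity, Fej\'er sums of bounded length approximate $F_N,F_N'$ in $L^1$, uniformly in $N$. So it is enough to integrate terms
\[
u_N(\theta)u_N'(\theta')\exp(iN\Xi),\quad \Xi=j\alpha+j'\alpha',
\]
over a coordinate rectangle, with $u_N,u_N'$ bounded and $j,j'$ fixed integers. The term $j=j'=0$ gives the claimed limit.

Suppose $(j,j')\ne(0,0)$. By two applications of Cauchy--Schwarz, the fourth power of the absolute value of the integral is at most a constant times
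\[
\int\exp iN\bigl(\Xi(\theta_1,\theta_1')-\Xi(\theta_1,\theta_2')-\Xi(\theta_2,\theta_1')+\Xi(\theta_2,\theta_2')\bigr).
\]
The phase is analytic. If it is not constant, its distribution is absolutely continuous, and the integral tends to $0$ by the Riemann--Lebesgue lemma. Otherwise $\partial\Xi/\partial\theta'$ does not depend on $\theta$. The cosine law gives
\[
\frac{\partial\Xi}{\partial\theta'}=\frac{j\sin\theta'-j'(\sin\theta'\cos d-\cos\theta'\sin d\cos\alpha')}{\sin\theta'\sin d\sin\alpha'}.
\]
The numerator must then vanish as $\alpha'\to0$ and as $\alpha'\to\pi$. This means $j\sin\theta'=j'\sin(\theta'-d)=j'\sin(\theta'+d)$ for all $\theta'$, so $j=j'=0$, a contradiction.
\end{proof}

\subsection{Matchings}

We use three known theorems.
\begin{itemize}
\item Kahn \cite[Theorem 1.2]{kahn}: For every $k$ and $\eta>0$, there is $\beta>0$ with the following property. Give nonnegative weights to the edges of a finite $k$-uniform hypergraph. Suppose the total weight is at most $1$ at each vertex, and less than $\beta$ at each pair of vertices. Then the hypergraph has a matching of size at least $1-\eta$ times the total weight.
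\item Haxell \cite{haxell}: Suppose a finite graph has maximum degree at most $d$, and its vertices are divided into nonempty classes of size at least $2d$. Then some independent set contains one vertex from each class.
\item McDiarmid \cite{mcdiarmid}: Suppose a function of independent random variables changes by at most $c_i$ when the $i$-th variable is changed. Then it deviates from its mean by at least $t$ with probability at most $2\exp(-2t^2/\sum c_i^2)$.
\end{itemize}

\section{Rearrangement of a Small Square}\label{square}

Let $\kappa$ be a sufficiently small power of $\frac12$, and put
\[
n=\kappa^{-1.9},\quad K=\kappa^{-0.97},\quad\tau=\kappa^3,\quad e=\kappa^{10}.
\]
In this section, $O(\cdot)$ and $o(1)$ refer to $\kappa\to0$. The scale $r$ is sufficiently small in terms of $\kappa$. At the end, $\kappa$ is fixed as an absolute constant.

\subsection{Stations}

A {\em chart of scale $r$} is a gnomonic projection to $\mathbb C$, enlarged by the factor $1/r$. A rotation that moves the origin a bounded distance has a {\em model} $z\mapsto\exp(i\alpha)z+v$. Here $v$ is the image of the origin, and the {\em angle} $\alpha$ is the direction of the image of the real axis there. All words below have length bounded in terms of $\kappa$. Therefore we may compute with models, up to errors $O_\kappa(r)$.

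Let $\mathcal D$ be the set of numbers $\delta=i^j2^{-t}$ with $\kappa^6\le|\delta|\le2^{-5}$. A {\em station} of scale $r$ is the square $\Delta=\{|\mathrm{Re}\,z|,|\mathrm{Im}\,z|\le K\}$ in such a chart, together with the following rotations, called {\em wires}.
\begin{enumerate}
\item For each $u\in\{\pm1,\pm i\}$, a {\em plain} wire with $|v-u|\le e$ and $|\alpha|\le3e$. We write $T_0$ for the one with $u=1$.
\item For each $\delta\in\mathcal D$, a wire $T_\delta$ with $|v-1-\delta|\le e$ and $|\alpha|\le3e$.
\item Two wires $R_\pm$ with $|v-1|\le e$ and $|\alpha\mp\tau|\le3e$.
\item At most $500$ {\em trimming} wires with $|v-1|\le e$ and $|\alpha|\le110e$. Their angles include one at least $100e$ and one at most $-100e$. The gaps between consecutive angles are at most $2e-\sqrt r$.
\end{enumerate}
The number of wires is at most $m=|\mathcal D|+506=O(\log\frac1\kappa)$. Inverses of wires are not available.

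\begin{lemma}\label{tune}
There is an integer $L=O(\log\frac1\kappa)$, $L\ge m$, with the following property. Let $|d-L|\le\frac1{30}$ and $|\alpha_0|\le20Le$. Then there is a set $\mathcal A$ of at most $500$ angles within $103e$ of $\alpha_0$, with gaps at most $2e-\sqrt r$, and reaching at least $101e$ from $\alpha_0$ on both sides, for which the following holds.

If $\alpha\in\mathcal A$, $z\in\Delta$ and $|z'-z-d|\le\kappa^7$, then there is a word $W$ of $L$ wires, of angle $\alpha$, with $|Wz-z'|\le\kappa^{11.5}$. The successive images of $z$ are within $\frac15$ of $z+1,z+2,\dots$. For given $z,z'$, we may instead ask that the angle is within $e$ of $\alpha_0+\tau$, or of $\alpha_0-\tau$.
\end{lemma}

\begin{proof}
Direct calculation shows that $w=T_\delta R_+T_0$ and $w'=T_0R_+T_\delta$ have the same angle, and differ by the translation
\[
t=-i\tau\delta+O(e+\tau^2|\delta|)=-i\tau\delta(1+o(1)).
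\]
Then $ww'$ and $w'w$ have the same angle, and differ by the translation $-i\tau t(1+o(1))$. So for each dyadic size in $[\kappa^{12},\kappa^5]$ and each of the four directions, we have a pair of words of bounded length and equal angle, that differ by this translation up to relative error $o(1)$.

The word $W$ has three sections. The {\em coarse} section has two letters for each size in $\mathcal D$, one for each coordinate, and each letter is $T_0$ or $T_{\pm\delta}$. The {\em fine} section has one word from each pair above, followed by as many $R_-$ as the word has $R_+$. The rest consists of trimming wires. We choose $L$ so that these are at least nine tenths of the letters.

Replacing $T_0$ by $T_\delta$ moves the end point by $\delta(1+o(1))$, because $eK=o(\kappa^6)$. If both coordinates of the error are at most $\frac32|\delta|$, then the best choice at size $|\delta|$ reduces them to at most $\frac34|\delta|$. Going through the sizes in decreasing order, we fix the coarse section so that $W0=d+O(\kappa^6)$.

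Next choose all but two of the trimming wires, so that the total angle of all the letters except those two is within $2e$ of $\alpha_0$. This is possible because each trimming wire can contribute $100e$ in either direction, and their angles have gaps at most $2e$. The sums of two trimming angles range beyond $\pm200e$, with gaps at most $2e-\sqrt r$. A minimal subfamily with the required range and gaps has fewer than $500$ members, and gives $\mathcal A$.

These choices, and the change of starting point from $0$ to $z$, alter the displacement by $O(LeK)$. The error at $z'$ is therefore still $O(\kappa^6)$. The same greedy procedure in the fine section reduces it to $O(\kappa^{12})$, without changing the angle. The deviation along the way is at most $\sqrt2/16+o(1)$. For the last statement, include one extra $R_\pm$, and do the coarse adjustment at the given $z$.
\end{proof}

\subsection{Cancellation}

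We define recursively when a pair $(P,Q)$ of polygons is {\em $r$-admissible}. Both must have diameter at most $r/1000$, and one of the following must hold.
\begin{itemize}
\item $P,Q$ are triangles of equal area and diameter at most $\kappa^{0.1}r$.
\item $P,Q$ are the non-overlapping unions of the $P_j$ and of the $Q_j$, for at most $n$ pairs $(P_j,Q_j)$ that are $\kappa r$-admissible.
\end{itemize}
Only finite recursions are allowed. The property is unchanged when $P$ and $Q$ are rotated separately.

\begin{proposition}\label{cancel}
In a station of scale $r$, let $P,Q\subset\{|z|\le\frac1{100}\}$ be polygons, such that $(P\setminus Q,Q\setminus P)$ is $r$-admissible. Then $\Delta\setminus Q$ can be divided into almost open sets, one for the identity and one for each wire, whose images form a partition of $\Delta\setminus P$.
\end{proposition}

\begin{proof}
We look for the corresponding bijection $\pi\colon\Delta\setminus Q\to\Delta\setminus P$. We reduce the problem to at most $n$ problems of the same kind at scale $\kappa r$. Lengths are measured in the chart, and equality of areas always refers to spherical area.

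\subsubsection*{Cutting}

We use the following observation. Suppose two polygons of equal area $O(\kappa^{1.1})$ each consist of $O(1/\kappa)$ convex pieces, with $O(1)$ sides each and total perimeter $O(1)$. A grid of mesh $\kappa^{1.1}/10$ cuts them into $O(\kappa^{-1.1})$ parts. Triangulate these parts, and repeatedly cut a triangle through a vertex to match the area of a triangle on the other side. We get $O(\kappa^{-1.1})$ pairs of triangles that are $\kappa r$-admissible.

We claim that $P\setminus Q$ and $Q\setminus P$ can be cut into at most $n$ pairs $(P_j,Q_j)$ of two kinds. A pair is either $\kappa r$-admissible, or consists of axis-parallel rectangles of equal area, with sides $\frac{\kappa}{2000}(1+O_\kappa(r))$.

Only the case of two triangles needs proof. Cut them into horizontal strips of height $\kappa/2000$, and fill each strip with consecutive rectangles of a fixed area as far as possible. Keep the same number of rectangles in both triangles, as many as possible. This number is $O(\kappa^{-1.8})$. The observation applies to the two remainders.

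\subsubsection*{Layout}

We use directed paths in the grid $\mathbb Z[i]$. A {\em ladder} with {\em hub} $b$ consists of $m$ closed paths. The $j$-th one starts at $b$, and goes $j$ steps up, $L$ right, $m+1-j$ up, $L+1$ left, $m+1$ down, and one right. We add an {\em entry}, which makes $L$ steps to the right and then one step up to $b$. We also add an {\em exit}, which leaves $b$ by $L+2$ steps to the right and then goes up past the ladder. All this fits in a block of side $O(L)$.

Arrange one block for each pair $(P_j,Q_j)$, in rows in the upper half plane. Connect the entries by a corridor below each row to a vertical path on the left. Connect the exits by a corridor above each row to a vertical path on the right. Join both vertical paths to $0$ along the real axis. We get a tree directed from $0$ to the hubs, and a tree directed from the hubs to $0$. The two trees and the ladders meet only at $0$ and the hubs. Since $\sqrt nL=o(K)$, the layout lies well inside $\Delta$.

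A step is carried out by the corresponding plain wire, except that the runs of $L$ steps to the right are carried out by Lemma \ref{tune}. The plain wires cause a total drift $O(K^2e)$. All the sets that we move stay within $\frac13$ of the grid points.

\subsubsection*{Smaller stations}

At a hub $b$, take a chart of scale $\kappa r$ with the same directions. Its square $\Delta_j$ has diameter $O(\kappa K)=o(1)$. We use one closed path of the ladder for each wire of a new station. The run is tuned so that the whole word sends $b$ to $b+\kappa v$, where $v$ is the prescribed value $u$, $1+\delta$ or $1$.

All the closed paths use the same plain wires, and we take $\alpha_0$ to be minus their total angle. Lemma \ref{tune} then gives the required angles. For the trimming wires we use all of $\mathcal A$. One set $\mathcal A$ serves all these paths, because the required displacements of their runs differ by $O(LeK)$. In the new chart, the error in $v$ is at most $\kappa^{10.5}+O_\kappa(r)<e$. The gaps are at most $2e-\sqrt r+O_\kappa(r)\le2e-\sqrt{\kappa r}$. So $\Delta_j$ is a station.

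Move $P_j$ along the first tree to a copy $P_j'$ near $b$. Similarly, take a copy $Q_j'$ near $b$ that the second tree moves exactly to $Q_j$. By Lemma \ref{tune}, we can prescribe the locations of the copies up to $\kappa^{11.5}$, and they are turned by angles $O(Ke)$. We place them within $\kappa/100$ of $b$.

We make the two copies of an admissible pair disjoint. We give the two copies of a pair of rectangles the same center, up to this accuracy. In the new chart, their two differences then have area $O(\kappa^8)$ and consist of $O(1)$ convex pieces, so the observation applies. In both cases $P_j',Q_j'$ satisfy the hypothesis of the proposition in $\Delta_j$.

\subsubsection*{Iteration}

Define $\pi$ to advance each copy of $P_j$ or $Q_j$ by one step along its tree. Copies at a common grid point are disjoint, because they are images or preimages of disjoint sets under the same word.

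Suppose $\pi_j\colon\Delta_j\setminus Q_j'\to\Delta_j\setminus P_j'$ solves the smaller problem. Whenever $\pi_j$ moves a point by a wire, let $\pi$ advance each point along the corresponding closed path by one step. Different paths use different points. Indeed, at a shared grid point they have either a common initial word or a common final word, and $\pi_j$ is injective. Let $\pi$ fix all the remaining points of $\Delta\setminus Q$. Then $\pi$ is the required bijection.

We apply this reduction recursively. Both $\pi$ and $\pi^{-1}$ are determined at once outside $O(L^2)$ copies of each $\Delta_j$. The total area of these copies is $O(nL^2\kappa^2)|\Delta|\le\frac12|\Delta|$. In each copy, the undetermined points form at most a copy of the set where $\pi_j$ or $\pi_j^{-1}$ is undetermined. By induction, after $t$ levels, each of $\pi,\pi^{-1}$ is determined on finitely many polygons, outside a set of area at most $2^{-t}|\Delta|$. No decision is ever changed. The limit is a bijection up to area zero, whose pieces are countable unions of polygons.
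\end{proof}

\section{Absorbers}\label{absorber}

A polygon $E$ is {\em $r$-thin} if it has diameter at most $r/1000$, and is either a triangle of diameter at most $\kappa^{0.1}r$, or a non-overlapping union of at most $n$ polygons that are $\kappa r$-thin. Again the recursion is finite.

Cut each triangle in such an $E$ into $k$ triangles of equal area. This gives $E=E_1\cup\dots\cup E_k$, and the pairs $(E,E)$ and $(E_i,E_1)$ are $r$-admissible.

\begin{proposition}\label{absorb}
There are $\eta_0,\rho_0,C>0$, depending only on the positions, such that the following holds for large $N$. Let $I$ be a union of intervals of length at least $1/N$, with $|I|\le\eta_0$. Let $D$ be a triangle of diameter at most $\rho_0/(1000N)$, with heights in $I$, and at distance at least $\sigma_0/2$ from the poles. Then there is a union $A_D\subset B$ of at most $C$ triangles and squares, of diameter at most $1/N$ each, with the following properties.
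\begin{enumerate}
\item $[A_D]=\one_{\Lambda D}+\one_Y$. The set $Y$ is at distance at least $\rho_0$ from the poles. Its heights avoid $I$, and lie in $C$ intervals of length $1/N$.
\item For every $(\rho_0/N)$-thin $E\subset D$, there is an almost open $A_D'\subset B$ with $[A_D']=[A_D]-\one_{\Lambda E}$.
\end{enumerate}
\end{proposition}

The rest of the section is the proof. We identify sets on the sphere that differ by an element of $\Lambda$.

\subsection{Nodes and Trees}

We build $A_D$ from a bounded number of {\em nodes}. A node is a triangle or square near a chosen point $x\in B$. After each choice, we add to $I$ intervals of length $2/N$ centered at all the heights of $x$.

Call $x$ {\em free} if its heights are at least $10/N$ away from $I$ and from each other, and $x$ is at least $\sigma_1$ away from $\pm a$ for all axes $a$. When the location of $gx$ is prescribed for some $g$, the corresponding height need not avoid $I$.

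We will choose points on arcs of level circles of length at least a constant $\delta$. By Lemma \ref{count}, if $\sigma_1$ and $|I|$ are small in terms of $\delta$, then at least half of the equally spaced points on such an arc are free. Likewise, most of the area of any fixed disc in $B$ is free. Nodes will have diameter at most $\sigma_1/(2N)$, and will lie within $2/N$ of their points. Then all their images are disjoint, except for the coincidences that we prescribe.

Let $D'$ be a copy of $D$ at distance at least $\sigma_0/2$ from the poles. We classify copies as inside or outside the belt by a marked point. If $D'$ is outside, choose $j$ by the second part of Lemma \ref{sweep}. By compactness, there are uniform $\delta,\gamma>0$ such that its conclusion holds along an arc of length $\delta$, with the other points closer to the equator by $\gamma$. If $D'$ is inside, at height $z$, take $j=0$ and the arc $X(z,\Omega)$. In either case, we find a free node $D''$ with $h_jD''=D'$.

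The node has two {\em states} $D''$ and $s_jD''$. The first covers $D'$, and the second does not. The other images that differ between the two states are its {\em branches}. Repeat the construction for each branch outside the belt. The branches inside the belt are the {\em leaves}. Because of $\gamma$, we get a {\em tree} of bounded size with {\em root} $D'$.

Prescribe whether the tree initially covers its root. Going down the tree, choose the initial states so that every branch other than a leaf is covered exactly once. Now change the states of all the nodes on the copies of a subset of $D'$. The net effect is confined to the root and the leaves. A leaf is a {\em source} if it becomes covered, and a {\em sink} if it becomes uncovered. Every change preserves the number of images. So there is one more source than sinks if the root becomes uncovered, and one fewer if it becomes covered.

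\subsection{Chains}

Let $\tilde s=h_0sh_0^{-1}$, and consider a rotation $g=\lambda_\ell\tilde s\lambda_{\ell-1}\cdots\lambda_1\tilde s\lambda_0$ with $\lambda_i\in\Lambda$. For a small set $D'$, let $h_0D_1,\dots,h_0D_\ell$ be its successive images just before each $\tilde s$. The nodes $D_i$, with states $D_i$ and $sD_i$, form a {\em chain}. Changing all their states on the copies of $E\subset D'$ uncovers $E$, covers $gE$, and has no other effect.

\begin{lemma}\label{chain}
There is a constant $\ell$ such that the following holds for every small $\varrho>0$, if $|I|$ is small enough in terms of $\varrho$ and $N$ is large. For $y,y'$ in the belt and any angle $\omega$, there is such a $g$ with $gy$ within $\varrho/N$ of $y'$, which turns directions at $y$ by $\omega\pm e/10$. The points of the chain are free, except for the heights shared with their neighbors or with $y,y'$. The constant $\delta$ does not depend on $\varrho$.
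\end{lemma}

Here directions are measured from the meridians.

\begin{proof}
Let $a,a'$ be the axes of $h_0,h_0s$. The step $h_0x\mapsto h_0sx$ at $x=X(z,z')$ turns directions by an angle $\vartheta(z,z')$ of constant sign, with
\[
\cos\vartheta(z,z')=\frac{\langle a,a'\rangle-zz'}{\sqrt{(1-z^2)(1-z'^2)}}.
\]
Since $\langle a,a'\rangle$ is close to $-\frac12$, the function $\vartheta(0,u)=\vartheta(u,0)$ is not constant.

By \eqref{generic}, we may fix $z_0,\dots,z_3$ in the interior of $\Omega$ with the following property. The heights of $X(z_0,z_1),X(z_1,z_2),X(z_2,z_3)$ differ from $\pm1$, and are distinct apart from the two forced equalities. Let $z,z'$ be the heights of $y,y'$, and consider the sequence
\[
z,0,u,0,u,\dots,0,z_0,z_1,z_2,z_3,z'.
\]
With a large fixed number of repetitions, some $u\in\Omega$ makes the total turning $\omega$ mod $2\pi$. Choose $\delta$ small enough that the heights along arcs of length $\delta$ give the turning within $e/20$, and keep the three special points as described.

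Follow the sequence forward from $y$ by free points, to a point $y_1$ of height near $z_0$. Follow it one step backward from $y'$, to a point $y_2$ of height near $z_3$. At least $N/C$ free steps lead from $y_1$ to heights near $z_1$, and these heights are $1/(CN)$ apart. Let $F$ be the union of the discs of radius $\varrho/(3N)$ about the orbits so reached. Define $F'$ in the same way from the free steps leading to $y_2$ from heights near $z_2$.

Both sets have perimeter $O(N)$, and area bounded below in terms of $\varrho$. By Lemma \ref{independent}, the set of $x\in X(\Omega\times\Omega)$ with $h_0x\in F$ and $h_0sx\in F'$ has area at least some $c_\varrho>0$, for large $N$. This is uniform in the data, since a sequence of exceptions would contradict that lemma. The points with a height within $10/N$ of $I$ have area at most $C|I|$. Therefore some such $x$ is free. It joins the two parts of the chain, with total error less than $\varrho/N$.
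\end{proof}

\subsection{Assembly}

Build a tree with root $D$ that initially covers $D$. Choose a {\em spare} node $D^*$, which is a free copy of $D$ whose images are at least $\sigma_0$ from the poles. This is possible after decreasing $\sigma_0$, if necessary. On each of its $k$ images, build a tree that initially does not cover its root. The total number of leaves is at most $n^{J_0}$, for a constant $J_0$.

Let $r=\sigma_1/(10KN)$. Choose a free square node $\Delta^*$ within $\eps/2$ of $c$, such that $\Delta=h_0\Delta^*$ is the square of a chart of scale $r$. This node has the $q$ states $t\Delta^*$, $t^q=1$, and is initially in the state $t=1$.

For each wire required in a station, take a different $t\ne1$. Add a chain from $h_0t\Delta^*$ back to $\Delta$, such that the composition with $h_0th_0^{-1}$ has the required model. Lemma \ref{chain} allows this. For the trimming wires, we aim at the angles $-101e,-100e,\dots,101e$. So $\Delta$ becomes a station, and one more state $t_*\ne1$ is still available.

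Add a chain from each source into $\Delta$. Add a chain from a subset of $h_0t_*\Delta^*$ onto each sink. Each of these chains marks a copy of $D$ in $\Delta$. We choose $\rho_0=\kappa^{J_1}rN$ with $J_1$ a large constant, and then choose $\varrho$. This lets us make the marked copies disjoint, inside a disc of diameter $\kappa^{J_0}r/1000$ about the center of $\Delta$. Finally, we choose $\eta_0$ small enough for all the choices.

Let $A_D$ be the union of all the nodes in their initial states, with chains in their first states. Each source is covered by its chain, and each sink by its tree. By freeness, the first part of Proposition \ref{absorb} holds.

For the second part, write $E=E_1\cup\dots\cup E_k$ as at the beginning of the section. Remove the copy of $E_1$ from the spare node. Switch the tree of $D$ on the copies of $E$, and the other $k$ trees on the copies of $E_1$. Switch the chain of each leaf on the corresponding copies. Let $P,Q\subset\Delta$ be the unions of the sets so marked by the sources and by the sinks. Switch $\Delta^*$ to the state $t_*$ on $h_0^{-1}Q$. The net effect is that $E$ and $Q$ are uncovered, and $P$ is covered twice.

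For some numbers $b,b'$, the set $P$ consists of $b+1$ copies of $E$ and $b'$ copies of $E_1$. The set $Q$ consists of $b$ copies of $E$ and $b'+k$ copies of $E_1$. We group them into $b$ pairs $(E,E)$, $b'$ pairs $(E_1,E_1)$, and the $k$ pairs $(E_i,E_1)$. These pairs are $\kappa^{J_1}r$-admissible, and hence $\kappa^{J_0}r$-admissible. There are at most $n^{J_0}$ of them. Therefore $(P,Q)$ is $r$-admissible.

Apply Proposition \ref{cancel}. On the piece belonging to each wire, switch $\Delta^*$ and the chain of that wire. The part of $\Delta$ covered by $\Delta^*$ and the wire chains changes from $\Delta\setminus Q$ to $\Delta\setminus P$. Now $\Delta$ is covered exactly once, and only $E$ has been lost. All the parts of the nodes are almost open. They do not overlap, because the sum of their functions $[\,\cdot\,]$ is at most $1$. Their union is $A_D'$. \qed

\section{Tiling of Most of the Sphere}\label{most}

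Fix $\sigma>0$. Let $Z=Z_N$ be $\Lambda$-invariant polygons of perimeter $O(N)$, containing the two $N$-gons of Lemma \ref{caps}. Let $U$ be the complement of $Z$. A point $x\in B$ is {\em good} if all its images lie in $U$.

We say $Z$ is {\em $\eta$-sparse} if every weak limit $\zeta$ of $\one_Z$ has the following property. For $i\ne j$, the mean of $\zeta(g_jx)$ is at most $\eta$ on every level circle of the axis of $g_i$ of radius at least $\sigma/2$.

\subsection{Fractional Tiling}

For a function $\psi$ on $B$, let $\deg\psi=\frac1N\sum_{\lambda,i}\psi\circ(\lambda g_i)^{-1}$. For $\Lambda$-invariant $F$, we have $\int F\deg\psi=\int\psi H_F$.

\begin{lemma}\label{fractional}
There is $\eta_1>0$, depending only on the positions, with the following property. If $Z$ is $\eta_1$-sparse and $\nu>0$, then for large $N$ there is $0\le\psi\le2/\Phi_0$ with $\deg\psi\le\one_U$ and $\int(\one_U-\deg\psi)\le\nu$.
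\end{lemma}

\begin{proof}
Let $F_N$ be a regular sequence vanishing on $Z$. Write $H_N=H_{F_N}$ and $H_N^-=\max\{-H_N,0\}$. We first show
\begin{equation}\label{dual}
\liminf\Bigl(\Phi_0\int F_N+2\int_{\rm good}\varphi H_N^-\Bigr)\ge0.
\end{equation}
Along a subsequence, let $f,w,\zeta$ be the weak limits of $F_N,|F_N|,\one_Z$, and let $\mu=\lim\int\varphi|H_N|$. Then $\int\varphi|H_f|\le\mu$. Lemma \ref{zonal} gives $\|f-f_0\|_1\le C_0\mu$. By $H_f=kf_0+H_{f-f_0}$, we also get $\|f\|_1\le C\mu$. Since $\Phi-\Phi_0$ has mean zero, Lemma \ref{quadrature} gives
\begin{equation}\label{mean}
\lim\int\varphi H_N=\int f\Phi\le\Phi_0\int f+\frac\mu2.
\end{equation}

For $t>0$, let $S_N$ be $F_N/t$ truncated to $[-1,1]$, and let $S$ be its weak limit. Integrate $\varphi H_N$ against $(S_N-S)(g_ix)$. By Lemma \ref{independent}, the terms $F_N(g_jx)$ with $j\ne i$ contribute $0$ in the limit. Since $F_NS_N\ge|F_N|-t$, we get
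\[
\int\varphi(x)(w-t-|f|)(g_ix)\,dx\le2\mu.
\]
Let $t\to0$, sum over $i$, and use $\Phi\ge\Phi_0/2$. This gives $\|w\|_1\le C_1\mu$, where $C_1$ depends only on the positions.

If $x$ is not good, then $H_N^-(x)\le\sum_{i\ne j}|F_N(g_ix)|\one_Z(g_jx)$. Also, $w$ vanishes on the polar caps. By Lemma \ref{independent} and sparseness,
\[
\limsup\int_{\rm not\ good}\varphi H_N^-\le k^2\eta_1\|w\|_1\le\frac\mu4,
\]
if $\eta_1=1/(4k^2C_1)$. Now $|H_N|=H_N+2H_N^-$ and \eqref{mean} give \eqref{dual}.

Fix $t>0$. Let $*$ denote convolution with a radial probability kernel, obtained by rescaling a fixed smooth kernel to radius $t/N$. It commutes with rotations. Consider the convex set of functions $0\le\psi\le2\varphi/\Phi_0$ supported on good points. We claim that the infimum of $\|(\deg\psi-\one_U)^*\|_1$ on this set tends to $0$.

Otherwise, by Hahn--Banach, along a subsequence there are $\Lambda$-invariant $|F|\le1$ with $\int(\deg\psi-\one_U)F^*$ bounded below by a positive constant, for all these $\psi$. The sequence $F_N=F^*\one_U$ is regular. Take $\psi=2\varphi/\Phi_0$ on the good points with $H_N<0$, and $\psi=0$ elsewhere. This contradicts \eqref{dual}.

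Take a nearly optimal $\psi$, and restrict $\psi^*$ to the good points. Since $Z$ has perimeter $O(N)$, the resulting function $\psi'$ satisfies $\|\deg\psi'-\one_U\|_1=O(t)+o(1)$. Finally, divide $\psi'(x)$ by $\max_i\max\{1,\deg\psi'(g_ix)\}$. The new degree is at most $\one_U$, and its integral drops by at most $k\int(\deg\psi'-1)_+$. We finish by choosing $t$ small.
\end{proof}

\subsection{Packing by Squares}

\begin{proposition}\label{pack}
If $Z$ is $\eta_1$-sparse, then there is $C$ with the following property. For every small $\nu>0$ and large $N$, there is a union $A_1\subset B$ of squares of side $(1-\nu)\nu/N$, such that $[A_1]\le\one_U$ and $\int(\one_U-[A_1])\le C\nu$.
\end{proposition}

\begin{proof}
Let $\ell=\nu/N$. Outside the discs of radius $\sigma/2$ about the poles, cut the sphere into {\em rows} of latitudes of width about $1/N$. Cut each row by meridians into $N$ congruent blocks. In a gnomonic chart of one block of each row, draw a square grid of mesh $\ell$, with uniformly random location and direction. Do this independently for different rows, and copy the grids by $\Lambda$. The {\em vertices} of a hypergraph are the $\Lambda$-orbits of the grid squares that lie in $U$ and in a block. There are $O(N)$ vertices.

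Consider squares $\xi$ of side $(1-\nu)\ell$. We measure sets of squares by the area of the center times the normalized direction. If $\xi$ is not near $Z$ or the boundary of a block, then it lies in a vertex with probability $p(1+o(1))$, where $p>0$ depends only on $\nu$. The squares lying in a given grid square have measure $p\ell^2(1+o(1))$.

Take $\psi$ from Lemma \ref{fractional}. Set $\psi(x)=0$ if two images of $x$ lie in the same row, or one image lies within $4\ell$ of $Z$ or the boundary of a block. This removes $O(\nu)$ from $\int\psi$. Give the edge $\{v_1,\dots,v_k\}$ the weight
\[
\frac1{Np^k\ell^2}\int\psi(\text{center of }\xi)\,d\xi,
\]
where the integral is over the squares whose $k$ images lie in $v_1,\dots,v_k$. The expected total weight is at least $(|U|-O(\nu))/(kN\ell^2)$.

Condition on the grid in the row of a vertex $v$. The weight at $v$ is a sum of $kN$ terms of size $O(1/N)$, indexed by the rotations $\lambda g_i$. Its mean is at most $1+o(1)$, because $\deg\psi\le1$. Each term involves $O(1)$ other rows. By Lemma \ref{count}, each other row is involved in $O(\sqrt N)$ terms. So the variance is $o(1)$. The same count shows that every pair of vertices has weight $O(N^{-1/2})$.

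The expected total excess of the vertex weights over $1$ is therefore $o(N)$. Removing the excess, we find an outcome to which Kahn's theorem applies. It gives a matching with at least $(|U|-O(\nu))/(kN\ell^2)$ edges of positive weight. Take one square $\xi$ for each edge. Their $kN$ copies each have area $(1-\nu)^2\ell^2(1+o(1))$, and all the copies are disjoint.
\end{proof}

\section{Tiling of the Whole Sphere}\label{whole}

We now find the set required by Lemma \ref{reduce}. The remaining parameters are $\sigma$, a set $R$, an integer $J$, and $N$, chosen in this order.

\subsection{The Reserve}

Choose $\sigma<\rho_0/2$ small, and take $A_0,I_\sigma$ from Lemma \ref{caps}. Let $V$ be the open set of heights outside $I_\sigma$ that belong to points farther than $\sigma_0$ from the poles. Choose a dense open $V'\subset V$ of very small measure.

Let $z$ be the height of a point at distance at least $\sigma/2$ from the poles. Lemma \ref{caps} gives an arc in $B$, on which one image has height $z$ and the others have heights in $V$. These other heights are nonconstant sinusoids, so they all lie in $V'$ on a smaller arc. By compactness, there is a finite union $R\subset V'$ of closed intervals, such that every $z$ has an arc of a fixed positive length on which the other heights lie in $R$.

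Take a $\Lambda$-invariant triangulation of the sphere away from the poles, by triangles of uniformly bounded shape and of diameter comparable to, and at most, $\rho_0/(1000N)$. The {\em reserve} consists of the triangles with a height within $1/N$ of $R$. For large $N$, they form at most $C|R|N$ orbits, with $C$ independent of $R$.

Start with $I$ equal to the union of $I_\sigma$ and the $3/N$-neighborhood of $R$. Apply Proposition \ref{absorb} to one triangle $D$ from each orbit in turn, each time adding the new intervals to $I$. We always have $|I|\le|I_\sigma|+C|R|\le\eta_0$. Therefore
\[
[A_0]+\sum_D[A_D]=\one_Z
\]
for a polygon $Z$ of perimeter $O(N)$ that contains the reserve.

The set $Z$ is $\eta_1$-sparse. Indeed, by Lemmas \ref{caps} and \ref{count}, the support of $[A_0]$ contributes at most $C\sqrt\sigma$ to the means in the definition. The rest contributes at most $C\sqrt{|R|/\sigma}$. Both are small by the choices of $\sigma$ and $V'$.

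From now on, constants may depend on $\sigma$ and $R$, but not on $J$. Let
\[
\nu=\kappa^{J/2},\quad t_j=\kappa^j\rho_0/N.
\]
Take $A_1$ from Proposition \ref{pack}, and let $W$ be the part of the sphere that is still uncovered.

\subsection{Covering the Remainder}

Take a $\Lambda$-invariant mesh of convex {\em cells} of bounded shape, with diameters comparable to, and at most, $t_{J+2}$. Each cell meets a bounded number of the convex pieces of $Z$ and of the copies of $A_1$. So $W$ can be cut into triangles of diameter at most $t_{J+2}$, of which at most $C$ meet any disc of radius $t_J$. We call their orbits {\em gaps}, and mark a point in each.

Let $W^+$ be the union of the cells within $10t_J$ of $W$. It has area $O(\nu)$, because $Z$ has perimeter $O(N)$, and $t_J$ is $O(\nu)$ times the side of the squares in $A_1$.

A {\em candidate} for a gap is a point $x\in B$, such that one image of $x$ is the marked point. We require the other $k-1$ images, called {\em targets}, to have heights in $R$ that are at least $10/N$ apart. By the choice of $R$ and Lemma \ref{count}, each gap has at least $c_1N$ candidates on one arc, where $c_1>0$. We use only these. A candidate determines a triangle in $B$, one of whose images is the gap, while the others lie in the reserve.

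Call a cell {\em crowded} if more than $C_2\sqrt\nu N$ candidates have a target within $2t_J$ of it. Let $y$ be a point in such a cell. Each of these candidates is within $3t_J$ of a point $x'$ with $g_jx'\in\Lambda y$ and $g_ix'\in W^+$, for some $i\ne j$. Each triple $(x',i,j)$ arises from at most $C$ candidates. So the union $\mathcal C$ of the crowded cells satisfies
\[
\sum_{i\ne j}\int\one_{W^+}(g_ix)\one_{\mathcal C}(g_jx)\,dx\ge C^{-1}C_2\sqrt\nu\,|\mathcal C|.
\]
For fixed $J$, both indicators are regular. By Lemmas \ref{independent} and \ref{count}, the left side is at most $C\sqrt\nu\,|\mathcal C|+o(1)$. For a large constant $C_2$, this forces $|\mathcal C|=o(1)$. Then there are $o(N)$ orbits of crowded cells. Discard the candidates with a target in such a cell. By Lemma \ref{count}, each gap loses $o(N)$ candidates.

Next we make the targets thin. Cut the latitudes into intervals of length $t_0$, and choose an independent uniform $u\in[0,1)$ for each interval. {\em Keep} the latitude $\theta$ if the first $J$ digits of $\theta/t_0+u$ mod $1$, in base $1/\kappa$, are all less than $\kappa^{-0.85}$. This has probability $\beta\ge\kappa^{0.15J}$. A candidate {\em survives} if the latitudes of all its targets are kept, which has probability $\beta^{k-1}$. We claim that some outcome has the following properties.
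\begin{itemize}
\item Every gap has at least $\frac12c_1\beta^{k-1}N$ surviving candidates.
\item For each cell that is not crowded, at most $2C_2\sqrt\nu\,\beta^{k-2}N$ surviving candidates have a target within $2t_J$ of it.
\end{itemize}
For the second count, we ignore the condition on the nearby target. Then both bounds hold for the means, with room to spare. In either count, each random variable affects $O(\sqrt N)$ terms by Lemma \ref{count}, and each term depends on fewer than $k$ variables. By McDiarmid's inequality, each bound fails with probability at most $2\exp(-c_J\sqrt N)$, where $c_J>0$. There are $O(N)$ bounds, so the claim follows.

Join two surviving candidates of different gaps if they have targets within $t_J$ of each other. This graph has degree at most $2kC_2\sqrt\nu\,\beta^{k-2}N$. Since $\sqrt\nu/\beta\le\kappa^{0.1J}$, Haxell's theorem applies when $J$ is large. It selects one candidate for each gap, with all the targets at least $t_J$ apart. Let $A_2$ be the union of the corresponding triangles. Then
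\[
[A_2]=\one_W+\sum_D\one_{\Lambda E_D},\quad E_D\subset D.
\]

Each $E_D$ is $t_0$-thin. To see this, let $j<J$, and take a set of targets of diameter at most $t_j$. Their latitudes are kept, and so lie in $O(\kappa^{-0.85})$ intervals of length $t_{j+1}$, with an absolute constant. Therefore the set splits into $O(\kappa^{-1.85})\le n$ sets of diameter at most $t_{j+1}/2000$. Start with the targets whose triangles meet $D$. After $J$ steps, each set is a single target. Its triangle meets $D$ in at most four triangles of diameter at most $t_{J+2}$, and these are $t_{J+1}$-thin. At each step $j\ge1$, the corresponding part of $E_D$ has diameter at most $t_j/2000+2t_{J+2}\le t_j/1000$.

By Proposition \ref{absorb}, we may replace each $A_D$ by an almost open $A_D'$ that no longer covers $E_D$. Then
\[
[A_0]+[A_1]+[A_2]+\sum_D[A_D']=1.
\]
In particular, these subsets of $B$ do not overlap. Their union $A$ is almost open and satisfies $[A]=1$. By Lemma \ref{reduce}, the theorem and the corollary are proved. \qed

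\end{document}
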